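\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{problem}{The Closure Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\W}{\mathscr W}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1.} #2\par\smallskip\noindent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title[Weak and strong limits in three dimensions]{Weak and strong limits of Sobolev homeomorphisms in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A weak limit of Sobolev homeomorphisms $g_k\colon\X\to\Y$ need not be injective or even continuous. In the plane such limits are known to be strong limits of diffeomorphisms. We study this question in $\R^3$. {\bf First}, we prove that if $2<p<\infty$, the $g_k$ agree near $\partial\X$, and their weak $\W^{1,p}$-limit has nonzero Jacobian almost everywhere, then it is a strong limit of diffeomorphisms of $\X$ onto $\Y$. For $p=2$ this is known to fail. {\bf Second}, in the pure displacement problem between Lipschitz domains, every weak limit of homeomorphisms with bounded elastic energy is a strong limit of smooth embeddings, again for all $2<p<\infty$. Both results rest on a {\bf third} one, which replaces a spatial diffeomorphism by another whose first two coordinates are controlled by the lengths of the images of the edges of a triangulation. Its proof uses normal surfaces.
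\end{abstract}

\maketitle

\section{Introduction}

Let $\X$ and $\Y$ be bounded domains in $\R^3$. In a pure displacement problem of Nonlinear Elasticity one fixes a boundary map and minimizes a stored energy, for instance
\begin{equation}\label{eq:energy}
\mathsf E[h]=\int_\X\big(|Dh|^p+\Phi(|J_h|)\big)\,dx,\qquad \lim_{t\to0}\Phi(t)=\Phi(0)=\infty ,
\end{equation}
among the homeomorphisms $h\colon\X\to\Y$ with those boundary values. Here $\Phi\ge0$ is a Borel function and $J_h=\det Dh$. Koski and Onninen~\cite{KO} point to two obstacles. The class of competitors may be empty, which is the subject of their Sobolev Jordan-Sch\"onflies problem. The class is also not weakly closed, so weak limits of homeomorphisms have to be admitted as deformations. The first obstacle is now understood in the plane~\cite{KOX,KLZZ}, and sufficient conditions are available for the ball in $\R^3$~\cite{HKO}. This paper concerns the second one.

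\begin{problem}
\emph{For which $p$ is a weak $\W^{1,p}$-limit of homeomorphisms also a strong limit of diffeomorphisms?}
\end{problem}

In the plane, under natural assumptions at the boundary, the answer is positive for all finite $p$. This is due to Iwaniec and Onninen~\cite{IO1,IO2} for $p\ge2$, and to De Philippis and Pratelli~\cite{DP} for smaller exponents. If the limit is itself a homeomorphism, the question is the Ball--Evans approximation problem. It was solved in the plane in~\cite{IKO,HP}, and recently in $\R^3$ in the preprints~\cite{O1,O2}.

Weak limits in $\R^3$ can be far from homeomorphisms, even when their Jacobian is positive. The Lipschitz map $(x_1,x_2,x_3\sqrt{x_1^2+x_2^2})$ squeezes a line to a point, and for $p<3$ a limit may be discontinuous and open cavities~\cite{MS}. For $p=2$ the answer is negative. Dole\v zalov\'a, Hencl and Mal\'y~\cite{DHM} found homeomorphisms of a ball, fixing its boundary and with bounded energy of the type~\eqref{eq:energy}, whose weak limit is not a strong limit of homeomorphisms. To our knowledge no positive answer for general non-injective limits in $\R^3$ was known for any exponent. The table summarizes the situation for $p\ge2$.

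\medskip
\begin{center}
\begin{tabular}{|l||l|l|}
\hline
The limit & $p=2$ & $2<p<\infty$\\ \hline
Planar & Positive~\cite{IO1} & Positive~\cite{IO1}\\
Spatial, a homeomorphism & Positive~\cite{O1} & Positive~\cite{O2}\\
Spatial, with nonzero Jacobian & Negative~\cite{DHM} & Theorem~\ref{thm:main}\\ \hline
\end{tabular}
\end{center}
\medskip

\subsection{Limits with nonzero Jacobian}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $2<p<\infty$, and let $g_k\in\W^{1,p}(\X,\R^3)$ be homeomorphisms of $\X$ onto $\Y$ which agree with each other outside a fixed compact subset of $\X$. Suppose that $g_k\wto f$ weakly in $\W^{1,p}(\X,\R^3)$ and $J_f\ne0$ almost everywhere. Then there are diffeomorphisms $h_j$ of $\X$ onto $\Y$ such that
\[h_j\to f\quad\text{strongly in }\W^{1,p}(\X,\R^3).\]
If the $g_k$ are diffeomorphisms, then each $h_j$ can be chosen to agree with them outside a compact subset of $\X$.
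\end{theorem}

We prove this for sequences of diffeomorphisms without using~\cite{O1,O2}. To pass to homeomorphisms we use once the statement of~\cite{O2}: \emph{for $2<p<\infty$, every $\W^{1,p}$-homeomorphism between bounded domains in $\R^3$ is a strong $\W^{1,p}$-limit of diffeomorphisms onto the same target.} Limits whose Jacobian vanishes on a set of positive measure are not covered here.

\subsection{Limits of finite elastic energy}
For the energies of elasticity the assumption on the Jacobian holds automatically. On Lipschitz domains it is then enough to prescribe the trace.

\begin{theorem}\label{thm:elastic}
Let $\X$ and $\Y$ be Lipschitz domains and $2<p<\infty$. Let $g_k\colon\overline\X\to\overline\Y$ be $\W^{1,p}$-homeomorphisms with common boundary values $\varphi$ and with $\sup_k\mathsf E[g_k]<\infty$. If $g_k\wto f$ in $\W^{1,p}(\X,\R^3)$, then there are smooth embeddings $h_j\colon\overline\X\to\R^3$ with $h_j\to f$ strongly in $\W^{1,p}(\X,\R^3)$.
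\end{theorem}

This applies in particular to the limit of any minimizing sequence. The traces of the $h_j$ converge to $\varphi$. We make no claim about the convergence of $\int\Phi(|J_{h_j}|)$.

\subsection{The replacement method}
The planar proofs for $p\ge2$ improve a map in small cells by the Rad\'o--Kneser--Choquet theorem and its $p$-harmonic variants. That theorem fails in $\R^3$~\cite{La}. Our substitute is Theorem~\ref{thm:replace}. It replaces a diffeomorphism onto a box by one with the same boundary values, for which \emph{two} of the three coordinates have energy at most
\[C\sum_e|e|^{3-p}\,(\text{length of the image of }e)^p,\]
where $e$ runs over the edges of a triangulation. The third coordinate is not controlled at all. We only use the theorem in thin layers of the target, and there the third coordinate can be squeezed out. Thin toroidal shells let us remove oscillation (Section~\ref{sec:osc}). Thin slabs let us remove concentration (Section~\ref{sec:conc}).

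Bounding a homeomorphism by the lengths of the image of a grid is an idea from~\cite{HP,KO,HKO}. Normal surfaces are due to Kneser and Haken, see~\cite{Ma}, and exchanging discs along curves of intersection is classical, see~\cite{FHS}. Covering by Lipschitz slabs follows Alberti, Cs\"ornyei and Preiss~\cite{ACP}, and the slabs exist thanks to a theorem of De Philippis and Rindler~\cite{DR}. Without the constraint of injectivity, the removal of concentration is the decomposition lemma of~\cite{FMP}.

From now on $2<p<\infty$, and $C$ denotes constants that depend only on $p$.

\section{Straightening one coordinate}\label{sec:one}

This section provides the first half of the replacement method. A \emph{model} is a product $M=F_1\times F_2\times I$, where $I$ is a compact interval and $F_1,F_2$ are either both compact intervals or both circles. A \emph{chart} is a bounded open set $W\subset\R^3$ together with a diffeomorphism $g=(g_1,g_2,g_3)\colon\overline W\to M$, smooth up to the boundary. The level sets of $g_1$ and $g_2$ are discs in the first case and annuli in the second. In Sections~\ref{sec:one} and~\ref{sec:replace} the subscripts of $g$ and $h$ denote coordinates.

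Write $d(x)=\dist(x,\partial W)$. A \emph{Whitney triangulation} $K$ is a locally finite triangulation of $W$ in which each tetrahedron $\tau$ has diameter at most $\frac1{100}\min_\tau d$ and contains a ball of radius $c_0\max_\tau d$. The absolute constant $c_0$ is fixed by the construction in Lemma~\ref{lem:grid}. For a Lipschitz function $\phi$ put
\[\E_K[\phi]=\sum_{e}|e|^{3-p}\Big(\int_e|\partial_e\phi|\Big)^p,\]
where the sum is over the edges of $K$.

\begin{lemma}\label{lem:one}
Let $(W,g)$ be a chart, $K$ a Whitney triangulation, $i\in\{1,2\}$ and $\eps>0$. There is a neighborhood $U$ of $\partial W$ in $\overline W$ with the following property. For every $\gamma>0$ there are a smooth map $u\colon\overline W\to F_i$ and a finite union $R\subset F_i$ of closed intervals with $|F_i\setminus R|<\gamma$ such that
\begin{enumerate}
\item $u=g_i$ on $U$;
\item every $s\in R$ is a regular value of $u$, and $u^{-1}(s)$ is homeomorphic to $g_i^{-1}(s)$;
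\item $\int_W|\nabla u|^p\le C\E_K[g_i]+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i=1$. When $F_1$ is a circle, affine functions are understood through local lifts.

\step{1}{Reducing to a finite problem.}
Near $\partial W$, the piecewise affine interpolant of $g_1$ on $K$ differs from $g_1$ by $O(d^2)$, and its gradient differs from $\nabla g_1$ by $O(d)$. Pass from $g_1$ to this interpolant by a cutoff in a layer $\{t<d<2t\}$, with $t$ small. The result is affine on all but finitely many tetrahedra. On the remaining ones, replace it by its secant approximation on a fine subdivision~\cite[\S9]{Mu2}. We obtain a piecewise linear function $\psi$ for which $\psi-g_1$ vanishes on $\partial W$ and has arbitrarily small Lipschitz norm. Then $\psi$ increases along the first coordinate lines of $g$, so $\tilde g=(\psi,g_2,g_3)$ is a homeomorphism onto $M$.

Call a tetrahedron of $K$ \emph{tame} if $\psi$ is affine on it and does not map it onto $F_1$. All but finitely many tetrahedra are tame. Choose a model $M'=F_1'\times F_2'\times I'$ in the interior of $M$ so large that $W'=\tilde g^{-1}(M')$ contains all the others in its interior and $|W\setminus W'|$ is small. Let $L$ be the union of the tetrahedra that meet $W'$. Finally, use a second cutoff, away from $L$, to make $\psi=g_1$ on a neighborhood $U_0$ of $\partial W$. Let $U$ be a smaller neighborhood with closure in $U_0$.

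\step{2}{Normalizing the level sets.}
Divide $F_1$ into at least three intervals $B_j$. The division points should include the endpoints of $F_1'$, if any, and the values of $\psi$ at all vertices of the subdivision that lie in $L$. Let $S_j$ be the level set of $\psi$ over the midpoint of $B_j$, and give it the \emph{weight} $|B_j|$. On an edge $e\subset L$, the points of $S=\bigcup S_j$ have total weight $\int_e|\partial_e\psi|$.

A surface is \emph{normal} if it meets each tetrahedron in discs, each of which crosses three or four edges once. The Kneser--Haken procedure~\cite[\S3.3]{Ma} makes $S$ normal in $L$ by finitely many moves of two kinds.
\begin{enumerate}[(a)]
\item A disc $D$ inside a tetrahedron meets $S$ exactly in $\partial D$, and it replaces the disc that $\partial D$ bounds in $S$. This removes closed curves from faces, and components other than discs from tetrahedra.
\item If a component of $S\cap\tau$ meets an edge twice, then $S$ is pushed across that edge within its star. This removes two points of intersection.
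\end{enumerate}
Neither move creates intersections with edges. We claim that the moves are realized by isotopies supported in $W'$, and that in a tame tetrahedron they can only delete some of the original flat discs.

This follows by induction on the moves. A tame tetrahedron contains only normal discs, and each $S_j$ meets each of its edges at most once. So the disc in (a) and the star in (b) lie in tetrahedra that are not tame. A nonempty $S_j\cap W'$ is a disc or an incompressible annulus. Hence in (a) the curve $\partial D$ bounds a disc in $S_j\cap W'$. Together with $D$ it bounds a ball in the irreducible manifold $W'$. This ball misses the other surfaces, because they reach $\partial W'$. The claim is proved.

Denote the resulting surfaces by $S_j'$. Their total weight $w_e$ on an edge $e\subset L$ satisfies
\begin{equation}\label{eq:weight}
w_e\le\int_e|\partial_e\psi| .
\end{equation}

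\step{3}{Thickening the normal discs.}
Let $\tau\subset L$, let $D$ be a component of $S_j'\cap\tau$, and write $B_j=[\alpha,\beta]$. The positive side of $D$ is the one that corresponds to larger values of $\psi$ under the isotopy. For a vertex $z$ of $\tau$, let $w(z,D)$ be the total weight of the discs in $\tau$ that separate $z$ from $D$. Define an affine function $\ell_D$ on $\tau$ by
\[
\ell_D(z)=\begin{cases}\beta+w(z,D)&\text{if $z$ is on the positive side of }D,\\ \alpha-w(z,D)&\text{if $z$ is on the negative side of }D.\end{cases}
\]
The \emph{thickened disc} $\{\alpha<\ell_D<\beta\}$ is foliated by flat normal discs of the same type as $D$. We make three observations.

First, the values of $\ell_D$ at the ends of an edge $e$ differ by at most $w_e$. Therefore
\begin{equation}\label{eq:grad}
\int_\tau|\nabla\ell_D|^p\le C\sum_{e\subset\tau}|e|^{3-p}w_e^p ,
\end{equation}
and the same bound holds for $\int_\tau\max_D|\nabla\ell_D|^p$.

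Second, the thickened discs are disjoint and arranged in the same order as the discs. Indeed, let $D'$ be another disc in $\tau$. Let $x_D$ be the one of the functions $\ell_D-\beta$ and $\alpha-\ell_D$ that increases towards $D'$, and define $x_{D'}$ symmetrically. At a vertex between $D$ and $D'$ both functions are nonnegative. At a vertex $z$ beyond $D$ we have $x_D(z)=-|B_j|-w(z,D)$, while $x_{D'}(z)\ge|B_j|+w(z,D)$. The case of a vertex beyond $D'$ is the same. Thus $x_D+x_{D'}\ge0$ on $\tau$. But each function is negative on its own thickened disc.

Third, $w(z,D)$ can be read off any edge from $z$ that crosses $D$: it is the weight met before reaching $D$. So the thickened discs match along common faces.

Define $v=\ell_D$ on each thickened disc. Every remaining piece of $\tau$ corresponds to a region between two consecutive surfaces $S_j'$, $S_{j+1}'$, and there we let $v$ be the common endpoint of $B_j$ and $B_{j+1}$. Beyond the first and last surface, if $F_1$ is an interval, we use its endpoints. This gives a piecewise linear function on $L$.

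The faces in $\partial L$ miss $W'$, so nothing has changed on them. Since $\psi$ is affine there and its vertex values are division points, $v=\psi$ on these faces. Extend $v$ by $\psi$ outside $L$. By~\eqref{eq:weight}, \eqref{eq:grad} and the choices in Step 1,
\[\int_W|\nabla v|^p\le C\E_K[g_1]+\eps/2 .\]
The level set of $v$ over the midpoint of $B_j$ is normally isotopic to $S_j'$ in $L$ and equal to it elsewhere. Hence it is homeomorphic to $S_j$.

\step{4}{Smoothing.}
Let $v(x)\in\inte B_j$. Near $x$ there is a smooth vector field along which $v$ has derivative at least $1$ almost everywhere. For $x\notin L$, take a multiple of the first coordinate field of $g$. For $x\in L$, the smallest simplex containing $x$ has no vertex in the thickened disc, so $v$ is affine and nonconstant on it near $x$. Take a constant field tangent to that simplex.

A partition of unity gives such a field on all of $v^{-1}(\inte B_j)$, tangent to $\partial W$. Its flow shows that all level sets over $\inte B_j$ are homeomorphic. Let $R$ be a union of closed subintervals of the $\inte B_j$ with $|F_1\setminus R|<\gamma$. Mollify $v$, and patch the result to $g_1$ by a cutoff in $U_0\setminus U$. For a small mollification radius, the function $u$ so obtained has derivative at least $1/2$ along the field over a neighborhood of $R$. Its level sets over $R$ then meet each flow line once, which gives (2). Since $u\to v$ in $\W^{1,p}$ as the radius tends to zero, (3) holds too.
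\end{proof}

\section{The general replacement result}\label{sec:replace}

We now straighten two coordinates at once. This result is used in both of the following sections.

\begin{theorem}\label{thm:replace}
Let $(W,g)$ be a chart, $K$ a Whitney triangulation and $\eps>0$. There is a diffeomorphism $h\colon\overline W\to M$ which agrees with $g$ near $\partial W$ and satisfies
\begin{equation}\label{eq:replace}
\int_W\big(|\nabla h_1|^p+|\nabla h_2|^p\big)\le C\big(\E_K[g_1]+\E_K[g_2]\big)+\eps .
\end{equation}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:one} gives two functions with the right level sets, but level sets from different families may intersect in superfluous circles. We remove these circles by exchanging discs, and then supply a third coordinate.

\step{1}{Choosing the walls.}
Apply Lemma~\ref{lem:one} for $i=1,2$. Choose a model $M'=F_1'\times F_2'\times I'$ in the interior of $M$, and put $W'=g^{-1}(\inte M')$. We take $M'$ so large that $\overline W\setminus W'$ lies in the interior of both neighborhoods $U$, and $\int_{W\setminus W'}|Dg|^p<\eps$. Then fix $\gamma$, small compared with $|F_i'|$ and with the distance from $M'$ to $\partial M$. We obtain $u=(u_1,u_2)$ and sets $R_1,R_2$, which we intersect with $F_1',F_2'$. Until Step 4 we work in $\overline{W'}$.

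After a $C^1$-small perturbation inside $W'$, which preserves the conclusions of the lemma, $u$ has only fold and cusp singularities~\cite{Le}. Its critical set $\Sigma$ is then a compact curve in $W'$, and $u|_\Sigma$ is an immersion off finitely many points. At critical points over $R_1\times R_2$, the differentials $du_1$ and $du_2$ are proportional, with ratio bounded away from $0$ and $\infty$. So the critical values in $R_1\times R_2$ lie on finitely many graphs of bi-Lipschitz functions.

For small $\delta>0$, fill each component of $R_i$ with as many consecutive intervals of length $\delta$ as fit in its interior. Let $s_m$ be the midpoints of these intervals in $R_1$. There is $c\in(0,1/4)$, depending on $u$ but not on $\delta$, for which we can pick a point $t_n$ in the middle third of each interval in $R_2$ so that
\begin{equation}\label{eq:regular}
[s_m-c\delta,s_m+c\delta]\times[t_n-c\delta,t_n+c\delta]\quad\text{contains no critical value}
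\end{equation}
for all $m,n$. Indeed, over an interval of length $\delta$ each graph comes close to a bounded number of the lines $y_1=s_m$. Each such encounter excludes a set of length $O(c\delta)$.

Since $|\Sigma|=0$, there is a neighborhood $V\Subset W'$ of $\Sigma$ with $c^{-p}\int_V|Du|^p<\eps$. Fix a smooth function $\lambda$ with values in $[c,1/4]$, equal to $c$ near $\Sigma$ and to $1/4$ outside $V$. Put
\[\xi_m=\frac{u_1-s_m}{\lambda\delta},\qquad \eta_n=\frac{u_2-t_n}{\lambda\delta}.\]
For small $\delta$, the function $\xi_m$ is a submersion on $\{|\xi_m|\le1\}$, and likewise for $\eta_n$. Moreover $(\xi_m,\eta_n)$ is a submersion on $\{|\xi_m|\le1,\,|\eta_n|\le1\}$. Near $\Sigma$ this follows from~\eqref{eq:regular}. Elsewhere $Du$ has rank two uniformly, and the terms involving $\nabla\lambda$ are $O(\delta)$ compared with $Du$. On the respective sets,
\begin{equation}\label{eq:xi}
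\delta|\nabla\xi_m|,\ \delta|\nabla\eta_n|\le\Lambda:=\lambda^{-1}\big(|Du|+\delta|\nabla\lambda|\big),
\end{equation}
and for small $\delta$ we have $\int_{W'}\Lambda^p\le C\int_W|Du|^p+C\eps$. All these submersions are proper and standard near $\partial W'$. So they are trivial bundles over $[-1,1]$ and $[-1,1]^2$.

The \emph{walls} are the surfaces $P_m=\{\xi_m=0\}$ and $Q_n=\{\eta_n=0\}$. They are discs or annuli, and walls of one family are disjoint. The compact one-manifold $P_m\cap Q_n$ has exactly two boundary points. Hence it consists of one arc and finitely many circles.

Each circle bounds a disc in both walls. For annuli the reason is that the cores of $P_m$ and $Q_n$ are independent in the homology of $W'$, so the circle is null-homologous in both. The arcs reach the boundary, so they lie outside all of these discs.

\step{2}{Exchanging discs.}
Cut all walls along all the circles. Each wall falls into one \emph{outer patch}, which contains its boundary and its arcs, and some \emph{inner patches}. An inner patch is a disc with holes, and has a distinguished outer boundary circle. Four patches meet at each circle. Two of them, one from each family, have it as a hole, and two have it as their outer boundary. Reglue them crosswise, so that each hole is filled by the inner patch from the other family.

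Every inner patch is now attached along its outer boundary to exactly one patch, its parent. Outer patches have no parent. The descendants of an outer patch therefore form a tree, and they fill each of its holes with a disc. Thus the outer patch of $P_m$ lies in a surface $\tilde P_m$ homeomorphic to $P_m$, and similarly we get $\tilde Q_n$. Any remaining components are closed, and we discard them.

To separate and thicken the new walls, work in the component of $\{|\xi_m|\le1,\,|\eta_n|\le1\}$ that contains a given circle. It is the product of the circle with the square $[-1,1]^2$. In the square, replace the crossing bands $|\xi|\le1/4$ and $|\eta|\le1/4$ by two disjoint bands that turn around opposite corners, as the regluing dictates. On each new band take a submersion onto $[-1/4,1/4]$ that equals $\pm\xi$ or $\pm\eta$ near the sides of the square. One fixed picture and its mirror image serve for all circles. Away from the circles we keep the bands $|\xi_m|\le1/4$ and $|\eta_n|\le1/4$.

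Each new wall is an outer patch with discs attached, so the signs can be chosen consistently. We obtain thickened walls $\hat P_m$, $\hat Q_n$ and submersions $\tilde\xi_m$, $\tilde\eta_n$ of these onto $[-1/4,1/4]$. They equal $\xi_m$, $\eta_n$ near the arcs and near $\partial W'$. Thickened walls of one family are disjoint, and $\hat P_m\cap\hat Q_n$ is the product of the arc with a square. By~\eqref{eq:xi},
\begin{equation}\label{eq:newxi}
\delta|\nabla\tilde\xi_m|\le C\Lambda\ \text{ on }\hat P_m,\qquad\delta|\nabla\tilde\eta_n|\le C\Lambda\ \text{ on }\hat Q_n .
\end{equation}

\step{3}{Supplying the third coordinate.}
We construct a diffeomorphism $\hat h\colon\overline{W'}\to M'$, equal to $g$ near $\partial W'$, with
\[\hat h_1=s_m+\tfrac\delta4\tilde\xi_m\ \text{ on }\hat P_m,\qquad \hat h_2=t_n+\tfrac\delta4\tilde\eta_n\ \text{ on }\hat Q_n .\]
Near $\partial W'$ these formulas agree with $g$, since $\lambda=1/4$ there.

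On $\hat P_m\cap\hat Q_n$ the pair $(\hat h_1,\hat h_2)$ is a bundle with interval fibers. We let $\hat h_3$ be a fiber coordinate, equal to $g_3$ near the ends. The arcs cut each wall into rectangles, and $\hat h$ is now given near their boundaries. Extend it over each rectangle. Then extend it over the thickened rectangle by the flow of a vector field that lifts $\partial/\partial y_1$, respectively $\partial/\partial y_2$, and agrees with the given one near the boundary.

The walls cut $M'$ into columns. The boundary of each column now corresponds to a $2$-sphere in $\overline{W'}$, which bounds a ball there by Alexander's theorem. No other rectangle enters this ball, since every rectangle reaches the bottom face $g_3=\min I'$. Each rectangle has one of these balls on either side, so the balls fill $\overline{W'}$. Finally, a diffeomorphism given near the boundary of a $3$-ball extends over the ball~\cite{Sm}. This completes the definition of $\hat h$. Extend it by $g$ to $\overline W$.

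\step{4}{Squeezing.}
We have no estimate for $\nabla\hat h_1$ outside the $\hat P_m$, or for $\nabla\hat h_2$ outside the $\hat Q_n$. However, the intervals $|y_1-s_m|\le\delta/16$ occupy one eighth of each of our intervals of length $\delta$, and these cover $F_1'$ up to a set of length $2\gamma$. So for every $\kappa>0$ there is a diffeomorphism $\sigma_1$ of $F_1$, preserving $F_1'$ and equal to the identity near any endpoints of $F_1$, with
\[0<\sigma_1'\le C,\qquad|\sigma_1-\mathrm{id}|\le C(\gamma+\delta),\]
and with $\sigma_1'\le\kappa$ on the part of $F_1'$ outside the intervals $|y_1-s_m|\le\delta/16$. Choose $\sigma_2$ in the same way.

Let $\Psi_i\colon M\to M$ replace $y_i$ by $y_i+\chi_i\,(\sigma_i(y_i)-y_i)$. Here $\chi_i$ is a cutoff function of the other two coordinates, equal to $1$ on $M'$ and vanishing near the ends of their ranges. Then $\Psi=\Psi_2\circ\Psi_1$ is a diffeomorphism of $M$. It is the identity near $\partial M$, and it equals $(\sigma_1(y_1),\sigma_2(y_2),y_3)$ on $M'$. By the choice of $\gamma$ it is $C$-Lipschitz.

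Put $h=\Psi\circ\hat h$. On $W\setminus W'$ we have $|Dh|\le C|Dg|$. On $W'$, by~\eqref{eq:newxi},
\[|\nabla h_1|+|\nabla h_2|\le C\Lambda+2\kappa|D\hat h| .\]
We choose $\kappa$ last. Then Lemma~\ref{lem:one}(3) gives~\eqref{eq:replace} with $C\eps$ in place of $\eps$, which suffices.
\end{proof}

To use the theorem we need a good triangulation. For a function $G\ge0$ on $W$, let $\A G(x)$ be the mean of $G$ over $B(x,d(x)/2)$. The maximal theorem gives $\|\A G\|_{L^p(W)}\le C\|G\|_{L^p(W)}$.

\begin{lemma}\label{lem:grid}
For every continuous $G\ge0$ on $W$ there is a Whitney triangulation with
\[\sum_e|e|^{3-p}\Big(\int_eG\Big)^p\le C\int_W(\A G)^p .\]
\end{lemma}

\begin{proof}
Triangulate a sufficiently fine Whitney decomposition of $W$ by coning from the centers of its faces and cubes. Only finitely many shapes occur. Move the vertices independently and uniformly at random, each in a ball whose radius is a small absolute multiple of the shortest adjacent edge. Every outcome is a Whitney triangulation.

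For an edge $e$, let $m_e$ be the mean of $G$ over $B(z,d(z)/10)$, where $z$ is one of its original endpoints. The expected mean of $G$ over $e$ is at most $Cm_e$. By Markov's inequality, the event that this mean exceeds $C'm_e$ has probability at most $C/C'$. It is independent of all but a bounded number of the other such events. For a large absolute constant $C'$, the Lov\'asz local lemma~\cite[Ch.~5]{AS} lets us avoid any finite set of them. By compactness we can avoid them all. It remains to note that $m_e\le C\A G$ on the tetrahedra containing $e$.
\end{proof}

\section{Removing the oscillation}\label{sec:osc}

Here we prove Theorem~\ref{thm:main} for sequences whose energy does not concentrate on a null set. Subscripts of $g$ and $h$ again index sequences. Measures converge in the weak-$*$ sense on $\overline\X$ or $\overline\Y$.

\begin{lemma}\label{lem:unif}
Let $g_k$ be homeomorphisms with $g_k\wto f$ in $\W^{1,p}(\X,\R^3)$.
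\begin{enumerate}[(a)]
\item If $f$ is continuous, then $g_k\to f$ locally uniformly.
\item Suppose that $|Dg_k|^p\,dx\to\nu$. Then for almost every $x\in\X$,
\[\lim_{r\to0}\ \limsup_{k\to\infty}\ \frac1r\sup_{z\in B(x,r)}|g_k(z)-f(x)-Df(x)(z-x)|=0 .\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B(x,2r)\Subset\X$. By Fubini's theorem there are radii $r_k\in(r,2r)$ such that, on the spheres $\partial B(x,r_k)$, the $g_k$ are bounded in $\W^{1,p}$ and $g_k-f\to0$ in $L^1$. As $p>2$, it follows that $g_k-f\to0$ uniformly on these spheres. A homeomorphism maps a ball into the convex hull of the image of its boundary. Since $r$ can be taken small, (a) follows.

For (b), take a point of $L^p$-differentiability of $f$ at which $\nu(\overline B(x,r))=O(r^3)$. If the conclusion failed, suitable rescalings of the $g_k$ would converge to the linear map $Df(x)$ weakly in $\W^{1,p}(B(0,2))$ but not uniformly on $B(0,1)$. This contradicts (a).
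\end{proof}

Fix a circle of radius $1$ through the origin, and $0<\vartheta<1/24$. For $j=0,\dots,6$, let $T_j$ be the solid torus of points at distance less than $\frac12-j\vartheta$ from the circle.

\begin{lemma}\label{lem:glue}
Let $A$ be an invertible linear map and $\Omega_j=A^{-1}(T_j)$. There is $\eps_0=\eps_0(A,\vartheta)>0$ with the following property. For every smooth embedding $g\colon\overline\Omega_0\to\R^3$ with $|g-A|<\eps_0$ there is a smooth embedding $h$, equal to $g$ near $\partial\Omega_0$ and to $A$ on $\Omega_6$, such that
\[\int_{\Omega_0\setminus\Omega_6}|Dh|^p\le C\int_{\Omega_0\setminus\Omega_6}(|Dg|+|A|)^p .\]
\end{lemma}

\begin{proof}
\step{1}{A topological interpolation.}
Let $\eta\ll\vartheta$, and let $\Gamma=\{x:\dist(Ax,\partial T_4)\le\eta\}$. By the Edwards--Kirby theorem~\cite[Theorem 5.1]{EK}, an embedding of an open set that is close enough to the inclusion can be made the identity on a given compact subset, by a small and compactly supported change. So, if $\eps_0$ is small in terms of $\eta$, there is an embedding $g^*$ with $|g^*-A|<\eta$ that equals $g$ on the outer side of $\Gamma$ and $A$ on the inner side. In dimension three, a homeomorphism can be uniformly approximated by diffeomorphisms, relative to a closed set near which it is already one~\cite{Bi,Mu1}. We may thus assume that $g^*$ is a smooth embedding. We have no bound on $Dg^*$ in $\Gamma$. Put
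\[W=(g^*)^{-1}(T_3\setminus\overline T_5)\subset\Omega_2\setminus\Omega_6 .\]

\step{2}{Shortening the edges.}
Take the triangulation $K$ of $W$ given by Lemma~\ref{lem:grid} for $G=|Dg|+|A|$. The set $\Gamma$ is at a definite distance from $\partial W$. So the number of edges that meet $\Gamma$ is bounded in terms of $A$ and $\vartheta$ alone.

A line meets the torus $\partial T_4$ in at most four points. By compactness, the sets $g^*(e\cap\Gamma)$ are therefore covered by boundedly many balls, whose radii tend to zero with $\eta$, uniformly in $g$ and $K$. Fix $\eta=\eta(A,\vartheta)$ so small that, after merging nearby balls, the doubled balls are disjoint and lie in $T_3\setminus\overline T_5$.

Let $\Theta$ be a $3$-Lipschitz diffeomorphism, supported in the doubled balls, that contracts each ball by a factor $\kappa$. For small $\kappa$, the curve $\Theta(g^*(e))$ has length at most $4\int_eG$ for every edge $e$.

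\step{3}{Replacing and squeezing.}
In toroidal coordinates, consisting of two angles and the distance to the core circle, $\Theta\circ g^*$ is a chart on $W$. These coordinates are bi-Lipschitz with an absolute constant. By Theorem~\ref{thm:replace} and Lemma~\ref{lem:grid}, we can change the map inside $W$ so that its two angular coordinates have energy at most $C\int_WG^p$.

Now compose with a $C$-Lipschitz diffeomorphism, supported in $T_2\setminus T_6$, that changes only the third coordinate and has derivative $\kappa'$ in that coordinate on $T_3\setminus T_5$. For small $\kappa'$, the third coordinate contributes arbitrarily little on $W$. Outside $W$ the derivative is at most $CG$.
\end{proof}

\begin{proposition}\label{prop:osc}
Let $g_k\colon\X\to\Y$ be diffeomorphisms with $g_k\wto f$ in $\W^{1,p}$ and $J_f\ne0$ almost everywhere. Suppose that $|Dg_k|^p\,dx$ converges to a measure $\nu$ with a density in $L^1(\X)$. Then $f$ is a strong $\W^{1,p}$-limit of diffeomorphisms of $\X$ onto $\Y$, each equal to some $g_k$ outside a compact set.
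\end{proposition}

\begin{proof}
Fix $\vartheta$. For almost every $x$, put $A=Df(x)$ and consider the solid tori $x+r\overline\Omega_0$. For small $r$, Lemma~\ref{lem:unif}(b) shows that Lemma~\ref{lem:glue} applies to the rescaled $g_k$ for all large $k$. We may also assume that the mean of $|Df-A|^p$ over the torus is less than $\vartheta$, and that the image of the torus under $g_k$ has diameter less than $\vartheta$ for large $k$.

By Vitali's theorem, finitely many disjoint tori of this kind cover $\X$ up to measure $\vartheta$. Replace $g_k$ in each of them. We get diffeomorphisms $h_k$ with $|h_k-g_k|\le\vartheta$. On the union of the inner tori $x+r\Omega_6$, the integral of $|Dh_k-Df|^p$ is at most $\vartheta|\X|$. The rest of $\overline\X$ is a closed set $H$ with $|H\cap\X|\le C\vartheta(1+|\X|)$, and
\[\limsup_{k\to\infty}\int_{H\cap\X}|Dh_k|^p\le C\nu(H)+C\int_{H\cap\X}|Df|^p+C\vartheta|\X| .\]
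The right side tends to zero with $\vartheta$, by absolute continuity. A diagonal sequence has the required properties.
\end{proof}

\section{Removing the concentration}\label{sec:conc}

It remains to deal with energy that concentrates on a null set. We first trap its image in thin layers of the target. A \emph{slab} is a set which, after a permutation of the coordinates, has the form
\[S=\{(y',y_3):y'\in Q',\ |y_3-\gamma(y')|\le w\},\]
where $Q'$ is a closed square and $\gamma$ is smooth and $4$-Lipschitz.

\begin{lemma}\label{lem:slab}
Let $\mu$ be a finite measure supported on a compact subset of $\Y$ of volume zero, and let $\eps,\eta>0$. There are finitely many disjoint slabs $S_j\subset\Y$ and a map $\Xi\colon\Y\to\Y$ such that
\begin{enumerate}
\item each $S_j$ has diameter less than $\eps$, $\sum|S_j|<\eta$, and $\mu(\Y\setminus\bigcup\inte S_j)<\eps$;
\item $|\Xi-\mathrm{id}|\le\eps$, and on each slab $\Xi(y)=(y',\gamma(y')+\mathrm{const})$;
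\item $\Xi$ is a uniform limit of compactly supported $C$-Lipschitz diffeomorphisms of $\Y$ whose derivatives converge almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a set \emph{$i$-null} if it meets in zero length every curve that is the graph of a $\frac14$-Lipschitz map over the $i$-th axis. We use the following theorem: \emph{a finite singular measure on $\R^3$ is concentrated on the union of a $1$-null, a $2$-null and a $3$-null Borel set.} Indeed, otherwise a nonzero part of it would have three independent Alberti representations~\cite[\S7]{AM}. That part would be absolutely continuous by~\cite[Corollary 1.12]{DR}, see also~\cite{DMR}.

By inner regularity, all but $\eps/2$ of $\mu$ is then carried by finitely many compact sets $E$, each $i$-null for some $i$, and each in the interior of its own cube $Q\subset\Y$. We may take these cubes from a fine grid, with diameter less than $\eps$. We treat each cube separately and assume $i=3$.

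Choose one point of $E$ from each cell of a $\delta$-grid that meets $E$. Order these points by putting $y\prec z$ when $y\neq z$ and $|z'-y'|\le(z_3-y_3)/4$. Let $m$ be the length of the longest chain. Then $m\delta\to0$ as $\delta\to0$. To see this, note that a chain has boundedly many points in each horizontal layer of the grid. The polygon through it is therefore within $C\delta$ of $E$ for a set of heights of measure at least $m\delta/C$. If $m\delta$ did not tend to zero, a limit of these polygons would meet $E$ in positive length.

By Mirsky's theorem, the points split into $m$ antichains. Each antichain lies on the graph of a $4$-Lipschitz function on $\R^2$, with values between the lowest and the highest level of $E$. Sort these functions pointwise, $\gamma_1\le\dots\le\gamma_m$. For a suitable $w=C\delta$, the layers $|y_3-\gamma_j|\le w/2$ cover $E$. Replace successively $\gamma_j$ by $\max(\gamma_j,\gamma_{j-1}+2w)$. The layers $|y_3-\gamma_j|\le w$ now have disjoint interiors, and their union has not decreased.

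Shift all layers vertically by less than $w/2$, so that their boundaries are $\mu$-null. They still cover $E$. Then decrease $w$ slightly and mollify the $\gamma_j$. The layers become smooth and disjoint, and their interiors miss an arbitrarily small part of the $\mu$-measure of $E$. The slabs are their parts over a square $Q'$, fixed in advance, that contains the projection of $E$ in its interior and lies inside the base of $Q$. For small $\delta$ we obtain (1).

Let $\chi$ be a fixed cutoff supported in $Q$, of the form $\chi_1(y')\chi_2(y_3)$. We take $\chi_1=1$ on $Q'$, and $\chi_2=1$ on an interval that contains the heights of all layers when $\delta$ is small. With $\beta(t)=\max(-w,\min(t,w))$, put
\[\Xi(y)=\Big(y',\ y_3-\chi(y)\sum_j\beta\big(y_3-\gamma_j(y')\big)\Big).\]
The sum is $5$-Lipschitz, and it is bounded by $mw$, which tends to zero with $\delta$. So for small $\delta$ the map $\Xi$ is $C$-Lipschitz, is nondecreasing in $y_3$, and satisfies (2). For (3), approximate $\beta$ by smooth functions whose derivatives are supported in $[-w,w]$ and take values in $[0,1)$.
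\end{proof}

We consider diffeomorphisms $g_k\colon\X\to\Y$ with $g_k\wto f$ in $\W^{1,p}$ that satisfy the following condition.
\begin{itemize}
\item[(H)] There are a compact set $X_0$ and an open set $X_1$, with $X_0\subset X_1\Subset\X$, such that $\bigcup_kg_k(X_1)\Subset\Y$ and $g_k\to f$ strongly in $\W^{1,p}(\X\setminus X_0)$.
\end{itemize}
Along a subsequence, $|Dg_k|^p\,dx\to\nu=\nu^a+\nu^s$. Here $\nu^a$ has a density in $L^1(\X)$, and $\nu^s$ is singular and supported in $X_0$.

\begin{proposition}\label{prop:conc}
Assume \emph{(H)} and $J_f\ne0$ almost everywhere. There are diffeomorphisms $h_j\colon\X\to\Y$, each equal to some $g_k$ outside a compact set, such that $h_j\wto f$ in $\W^{1,p}$ and $|Dh_j|^p\,dx$ converges to a measure at most $C\nu^a$.
\end{proposition}

\begin{proof}
Fix $\eps>0$. We pass to subsequences freely.

\step{1}{Isolating the concentration.}
Choose a compact null set $N\subset X_0$ with $\nu^s(\overline\X\setminus N)<\eps$, and denote its closed $r$-neighborhood by $N_r$. Let $r_k\to0$ so slowly that $\int_{N_{r_k}}|Dg_k|^p\to\nu(N)$. Write $|Dg_k|=a_k+b_k$, where $b_k$ is the restriction of $|Dg_k|$ to $N_{r_k}$. Then $b_k\to0$ in $L^1$, and
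\begin{equation}\label{eq:a}
a_k^p\,dx\to\nu^a+\nu^s|_{\overline\X\setminus N}.
\end{equation}
For every compact $S\subset\Y$ we have
\begin{equation}\label{eq:preimage}
\limsup_{k\to\infty}\int_{g_k^{-1}(S)}a_k^p\le\nu^a(f^{-1}(S))+\eps .
\end{equation}
Indeed, the closures of $\bigcup_{k\ge n}g_k^{-1}(S)$ decrease to a closed set. By Lemma~\ref{lem:unif}(b), almost every point of this set lies in $f^{-1}(S)$, and~\eqref{eq:a} applies.

Since $J_f\ne0$ almost everywhere, the area formula shows that preimages under $f$ of null sets are null. Hence there is $\eta>0$ such that
\begin{equation}\label{eq:eta}
\nu^a(f^{-1}(S))<\eps\qquad\text{whenever }|S|<\eta .
\end{equation}

\step{2}{Making the image of the concentration singular.}
We find diffeomorphisms $\tilde g_k\colon\X\to\Y$, equal to $g_k$ outside compact sets $V_k$ with $|V_k|<\eps$, and nonnegative functions $c_k,\tilde b_k$ with the following properties.
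\begin{enumerate}[(i)]
\item $|D\tilde g_k|\le a_k\mathbf 1_{\X\setminus V_k}+c_k+\tilde b_k$, and $\limsup\int c_k^p\le C\eps$.
\item $\tilde b_k$ is bounded in $L^p$ and tends to zero in $L^1$.
\item There is a compact null set $Z\subset\Y$ such that $\dist(\tilde g_k,Z)\to0$ uniformly on $\{\tilde b_k>0\}$.
\item $\displaystyle\lim_{r\to0}\limsup_{k\to\infty}\,\sup\{|\tilde g_k(x)-\tilde g_k(z)|:\tilde b_k(x)>0,\ |x-z|<r\}=0$.
\end{enumerate}

Suppose first that $p\ge3$. Homeomorphisms bounded in $\W^{1,3}$ are locally equicontinuous~\cite[Ch.~2]{HK}. So $f$ is a continuous monotone $\W^{1,3}$-map, and it takes null sets to null sets~\cite{MM}. We may take $\tilde g_k=g_k$, $V_k=\emptyset$, $c_k=0$, $\tilde b_k=b_k$ and $Z=f(N)$.

Now let $p<3$. Choose $\rho>0$ so that $V=N_{10\rho}$ lies in $X_1$, $|V|<\eps$ and $\nu(V\setminus N)<\eps$. By Fubini's theorem, for each $k$ there is a translate of the cubical grid of side $\rho$ whose $2$-skeleton $P_k$ satisfies
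\begin{equation}\label{eq:skeleton}
\rho\int_{P_k\cap V}G\le C\int_VG\qquad\text{for }G=a_k^p,\ b_k^p,\ b_k .
\end{equation}
Let $V_k\subset V$ be the union of the cubes that meet $N_{3\rho}$. In such a cube $Q$, with center $x_Q$, let $\pi$ be the radial projection onto $\partial Q$. Then
\[|D(g_k\circ\pi)(x)|\le C\frac{\rho}{|x-x_Q|}\,(a_k+b_k)(\pi(x)).\]

Because $p<3$, the map $\pi$ is a limit, in $\W^{1,p}(Q)$ and locally uniformly off $x_Q$, of compactly supported diffeomorphisms $\theta$ of $\inte Q$. To construct them, expand a tiny rounded cube about $x_Q$ linearly until it nearly fills $Q$, and push the rest radially towards $\partial Q$. Then $|D\theta|\le C\rho/|x-x_Q|$, and dominated convergence applies. Put $\tilde g_k=g_k\circ\theta$ in each cube. As $g_k$ is smooth, we can arrange that $\tilde g_k$ is within $1/k$ of $g_k\circ\pi$ in $\W^{1,p}(V_k)$, and also uniformly at distance more than $\rho/k$ from the centers.

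For small $t>0$, define
\[\tilde b_k(x)=C\frac{\rho}{|x-x_Q|}\,b_k(\pi(x))\qquad\text{if }x\in Q\subset V_k\text{ and }|x-x_Q|>t\rho,\]
and $\tilde b_k=0$ elsewhere. Let $c_k$ collect all remaining terms on $V_k$. By~\eqref{eq:skeleton},
\[\limsup_{k\to\infty}\int c_k^p\le C\nu(V\setminus N)+Ct^{3-p}\nu(N),\]
which gives (i) for small $t$. Property (ii) also follows from~\eqref{eq:skeleton}.

Because $p>2$, the restrictions of $g_k$ to the faces in $V_k$ are uniformly H\"older continuous. Along a subsequence the grids converge, and these restrictions converge uniformly to finitely many $\W^{1,p}$-maps of squares. The images of these maps have volume zero, and they lie in $\Y$ by (H). Their union is the set $Z$ in (iii). Finally, for large $k$, a point with $\tilde b_k>0$ lies away from the center of a cube all of whose neighbors are in $V_k$. Near such points the maps $g_k\circ\pi$ are uniformly H\"older continuous, which gives (iv).

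\step{3}{Replacing the map in the slabs.}
The images of the measures $\tilde b_k^p\,dx$ under $\tilde g_k$ converge to a measure $\mu$, which is supported in $Z$ by (iii). Apply Lemma~\ref{lem:slab} to $\mu$, $\eps$ and $\eta$. Choose a compact set $E\subset\bigcup\inte S_j$ with $\mu(\Y\setminus\inte E)<\eps$. Write $\tilde b_k=b_k'+b_k''$, where $b_k'$ is the restriction to $\tilde g_k^{-1}(E)$. Then
\begin{equation}\label{eq:b2}
\limsup_{k\to\infty}\int(b_k'')^p\le\eps .
\end{equation}

For each slab, $\tilde g_k$ is a chart on $W_{j,k}=\tilde g_k^{-1}(\inte S_j)$ in the coordinates $(y',y_3-\gamma(y'))$. Replace it there by means of Theorem~\ref{thm:replace} and Lemma~\ref{lem:grid}, and call the resulting diffeomorphism of $\X$ onto $\Y$ $\hat g_k$. On $W_{j,k}$, the map $\Xi\circ\hat g_k$ depends only on the two controlled coordinates $y'$. Hence
\begin{equation}\label{eq:slabenergy}
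\int_{W_{j,k}}|D(\Xi\circ\hat g_k)|^p\le C\int_{W_{j,k}}\big(\A|D\tilde g_k|\big)^p+\frac1k ,
\end{equation}
where $\A$ is the averaging operator of $W_{j,k}$.

The term $b_k'$ disappears from this estimate in the limit. By (iv), there is $r>0$ such that for large $k$ the set $W_{j,k}\cap\{b_k'>0\}$ has distance at least $r$ from $\partial W_{j,k}$. Every averaging ball that meets this set has radius at least $r/3$. So by (ii),
\[\A b_k'\le Cr^{-3}\|\tilde b_k\|_{L^1}\to0 .\]
For the other terms we use that $\A$ is bounded on $L^p$. Summing~\eqref{eq:slabenergy} over $j$, and using (i), \eqref{eq:preimage}, \eqref{eq:eta} and~\eqref{eq:b2}, we obtain
\[\limsup_{k\to\infty}\sum_j\int_{W_{j,k}}|D(\Xi\circ\hat g_k)|^p\le C\eps .\]
Outside the $W_{j,k}$ we have $b_k'=0$, and so $|D(\Xi\circ\hat g_k)|\le C(a_k+c_k+b_k'')$.

\step{4}{Finishing the proof.}
By Lemma~\ref{lem:slab}(3) and dominated convergence, we may replace $\Xi$ by a diffeomorphism, changing $\Xi\circ\hat g_k$ by less than $1/k$ in $\W^{1,p}$ and uniformly. We obtain diffeomorphisms $h_k^\eps\colon\X\to\Y$, equal to $g_k$ outside compact sets, with
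\[|Dh_k^\eps|^p\le Ca_k^p+R_k,\qquad\limsup_{k\to\infty}\int_\X R_k\le C\eps ,\]
for some functions $R_k\ge0$. Moreover, $|h_k^\eps-g_k|\le3\eps$ outside $V_k$ for large $k$. Now take $\eps=1/j$ and $k=k_j$ large. The resulting sequence converges to $f$ in $L^p$ and is bounded in $\W^{1,p}$. By~\eqref{eq:a}, every limit of its energy measures is at most $C\nu^a$.
\end{proof}

\section{Approximating a weak limit}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let the $g_k$ agree outside the compact set $X_0$, and fix an open set $X_1$ with $X_0\subset X_1\Subset\X$. The image $g_k(X_1)$ does not depend on $k$. If the $g_k$ are diffeomorphisms, then (H) holds. Proposition~\ref{prop:conc} gives a new sequence whose energy measures have an absolutely continuous limit. Proposition~\ref{prop:osc} turns it into a strongly convergent one. Both steps change each map only in a compact set.

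In general, use~\cite{O2} to replace $g_k$ by a diffeomorphism of $\X$ onto $\Y$ within $1/k$ of it in $\W^{1,p}$. By Lemma~\ref{lem:unif}(a), we may also assume that the two maps differ by less than $1/k$ on $\overline X_1$. The new sequence converges weakly to $f$ and satisfies (H), so the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elastic}]
We first check that $J_f\ne0$ almost everywhere. Along a subsequence, the measures $|Dg_k|^p\,dx$ converge, and $\Phi(|J_{g_k}|)\,dx$ converges to a finite measure $m$. Almost every $x$ satisfies the conclusion of Lemma~\ref{lem:unif}(b) and $m(\overline B(x,r))=O(r^3)$. Suppose that $J_f(x)=0$ at such a point. Then
\[\limsup_{k\to\infty}\int_{B(x,r)}|J_{g_k}|\le\limsup_{k\to\infty}|g_k(B(x,r))|=o(r^3).\]
So $|J_{g_k}|$ is arbitrarily small on half of the ball, for small $r$ and large $k$. This forces $m(\overline B(x,r))/r^3\to\infty$, a contradiction.

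A Lipschitz domain has a bi-Lipschitz reflection across its boundary, defined in a neighborhood of the boundary. Denote these reflections by $R_\X$ and $R_\Y$. Extend every $g_k$ to a thin outer collar of $\X$ by the one map $R_\Y\circ g_1\circ R_\X$. Since all $g_k$ equal $\varphi$ on $\partial\X$, the extensions are $\W^{1,p}$-homeomorphisms between two fixed larger domains, and they agree outside $\overline\X$. Their weak limit has nonzero Jacobian almost everywhere; in the collar this holds because $\mathsf E[g_1]<\infty$. Apply Theorem~\ref{thm:main} and restrict the resulting diffeomorphisms to $\overline\X$.
\end{proof}

\end{document}
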